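\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\D}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\ent}{\mathrm{Ent}}
\newcommand{\vare}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Area}{Area}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Entropy, total curvature and uniqueness for translators]{Entropy, total curvature and uniqueness for Lagrangian translators in $\C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
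For general ancient mean curvature flows of surfaces, entropy controls neither curvature nor topology. We show that it controls both for Lagrangian translators in $\C^2$ with bounded Lagrangian angle, by means of a B\'ezout inequality. As an application, we prove that those with entropy less than three are the planes, the products of a grim reaper with a line, and the Joyce--Lee--Tsui translators. This completes the classification of exact almost calibrated ancient Lagrangian mean curvature flows in $\C^2$ with entropy less than three.
\end{abstract}

\maketitle

\section{Introduction}

Let $(\zeta,z)$, $z=x+iy$, be coordinates on $\C^2$, with complex structure $J$, K\"ahler form $\omega$ and $\Omega=d\zeta\wedge dz$. An oriented surface $L$ is \emph{Lagrangian} if $\omega|_L=0$. In that case $\Omega|_L=e^{i\theta}dA$, where $\theta$ is the \emph{Lagrangian angle}, and the mean curvature vector is $H=J\D\theta$. We say that $L$ is \emph{almost calibrated} if $\sup\theta-\inf\theta<\pi$. The second fundamental form is denoted by $A$.

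In this paper a \emph{translator} is a smooth, connected, properly immersed, oriented Lagrangian surface without boundary such that
\begin{equation}\label{eq:translator}
H=T^\perp
\end{equation}
for a constant vector $T\neq0$. Then $L_t=L+tT$ is an eternal mean curvature flow. Translators serve as models for Type II singularities. Simple examples are the planes containing $T$, and the products of a grim reaper with a line, which we call \emph{grim reaper planes}. Joyce, Lee and Tsui \cite{JLT} found almost calibrated examples
\begin{equation}\label{eq:JLT}
(u,s)\longmapsto\Big(u\gamma(s),\ \tfrac12\big(u^2-|\gamma(s)|^2\big)+i\vartheta(s)\Big),
\end{equation}
where $\gamma$ is a self-expanding plane curve with tangent angle $\vartheta$ (see the appendix).

The \emph{entropy} of Colding and Minicozzi \cite{CM} is
\[
\ent[L]=\sup_{X_0\in\C^2,\ \lambda>0}\ \frac1{4\pi\lambda}\int_Le^{-\frac{|X-X_0|^2}{4\lambda}}\,dA .
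\]
A limit of rescalings of a compact flow with single-valued angle has finite entropy and bounded angle, so these are natural hypotheses.

Su and Zhao \cite{SZ} proved that an ancient embedded curve shortening flow has finite entropy if and only if it has finite total curvature, and asked how the two conditions are related in higher dimensions. Choi, Seo, Su and Zhao \cite{CSSZ} have since classified these flows. In dimension two, Scherk's singly periodic minimal surface has entropy two, infinite total curvature and infinite topology. By contrast, special Lagrangian surfaces of finite entropy are algebraic curves after a hyperk\"ahler rotation \cite{LLS}. An algebraic curve of degree $m$ has entropy $m$ and satisfies Pl\"ucker's bound $\int|A|^2\le4\pi m(m-1)$.

For translators the integral of $|A|^2$ can diverge: the examples \eqref{eq:JLT} have $\int|H|^2=\infty$. Our first result is that the mean curvature is the only source of divergence, and that the constant of the algebraic case persists.

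\begin{theorem}\label{thm:A}
Let $L\subset\C^2$ be a translator with bounded angle and finite entropy $m$. Then $m$ is an integer, and
\[
\int_L\big(|A|-|H|\big)^2\,dA\le4\pi m(m-1),\qquad b_1(L)\le\frac{m(m-1)}2 ,
\]
where $b_1$ is the first Betti number. If $L$ is almost calibrated, then $b_1(L)\le\frac12(m-1)(m-2)$.
\end{theorem}

Neves \cite{Neves} and Lambert--Lotay--Schulze \cite{LLS} showed that tangent flows and blow-downs of Lagrangian flows with bounded angle are unions of special Lagrangian cones. In $\C^2$ the first nontrivial case is that of two planes, and three kinds of solutions asymptotic to two planes appear in Joyce's conjectural description of singularities \cite{Joyce}: Lawlor necks, expanders, and the translators \eqref{eq:JLT}. Uniqueness is known for the first two \cite{LN,IJS,LLS}. For translators there are rigidity theorems characterizing the plane, such as those of Neves and Tian \cite{NT}, but to our knowledge the uniqueness of \eqref{eq:JLT} has been open. We prove it without any assumption of symmetry, exactness, embeddedness, bounded curvature or finite topology.

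\begin{theorem}\label{thm:B}
A translator in $\C^2$ with bounded angle and entropy less than $3$ is a plane, a grim reaper plane, or, up to a dilation, a translation and a unitary transformation, a Joyce--Lee--Tsui translator.
\end{theorem}

Lotay, Schulze and Sz\'ekelyhidi \cite{LSS} proved that an exact almost calibrated ancient solution in $\C^2$ with entropy less than $3$ is special Lagrangian, a union of planes, or a translator. Here \emph{exact} means that the Liouville form restricts to an exact form. Theorem~\ref{thm:B} identifies the translators in their list.

\begin{corollary}\label{cor:C}
Let $(L_t)$ be a smooth, connected, properly immersed, exact, almost calibrated ancient Lagrangian mean curvature flow in $\C^2$ with entropy less than $3$. Then it is a static plane, a static Lawlor neck, a static hyperk\"ahler rotation of a complex parabola, or a Joyce--Lee--Tsui translator.
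\end{corollary}

Both theorems come from a B\'ezout inequality (Theorem~\ref{thm:bezout}): two suitably normalized translators of entropies $m$ and $m'$ have at most $mm'/2$ isolated intersections, counted with multiplicity. It replaces Angenent's Sturm theorem \cite{Ang}, with the coordinate in the direction $-T$ playing the role of time.

Several ideas are borrowed. Lagrangian translators are calibrated for a conformal metric \cite{Su}, and in $\C^2$ a pointwise hyperk\"ahler rotation turns them into pseudoholomorphic curves, whose intersections are positive \cite{MW,MS}. Bounding total curvature by counting preimages of a Gauss map follows \cite{SZ}. Proving uniqueness by comparison with a tangent member of a family of solutions is in the spirit of G\'alvez and Mira \cite{GM}. The new point is a global count which needs no description of the surfaces in the direction $-T$, where their geometry is not known in advance. We do not prove a converse to Theorem~\ref{thm:A}, and we do not classify translators of entropy at least $3$.

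Section 2 contains the local identities and the asymptotics that follow from finite entropy. In Section 3.1 we prove the B\'ezout inequality, and in Sections 3.2 and 3.3 we deduce the two halves of Theorem~\ref{thm:A}. Section 4 proves Theorem~\ref{thm:B} and Corollary~\ref{cor:C}. The model surfaces are computed in the appendix.

\section{Preliminaries}

\subsection{The angle function}
After a dilation and a unitary transformation, $T=-\pa_x$. Then \eqref{eq:translator} reads $\D\theta=\D y$, so after a translation
\[
\theta=y\quad\text{on }L .
\]
We call such a translator \emph{normalized}. This class is preserved by the translations by vectors in $\R^3:=\{y=0\}$ and by the screw motions $S_\vare(\zeta,z)=(e^{i\vare}\zeta,z+i\vare)$. Translators are real analytic. If $\theta\equiv c$, then $\pa_x$ is everywhere tangent, and $L$ is a translate of the plane $P_c=e^{ic}\R\times\R$.

Define real one-forms, invariant under all these symmetries, by
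\[
\alpha_1+i\beta_1=e^{-iy}d\zeta,\qquad \alpha_2+i\beta_2=dz .
\]
Let $\cJ=\cJ_y$ be the orthogonal almost complex structure for which $\varphi_1=\alpha_1+i\alpha_2$ and $\varphi_2=\beta_1-i\beta_2$ are complex linear. It depends only on $y$, it induces the standard orientation of $\C^2$, and
\begin{equation}\label{eq:flip}
\cJ_{y+\pi}=-\cJ_y .
\end{equation}
Its K\"ahler form is $\Re(e^{-iy}\Omega)$, and $\varphi_1\wedge\varphi_2=\omega-i\Im(e^{-iy}\Omega)$. Hence an oriented surface is Lagrangian with $\theta=y$ if and only if it is $\cJ$-holomorphic.

For $V\in\R^3$ put $\ell_V(X)=\langle JV,X\rangle$. We write $\ell_c=\Im(e^{-ic}\zeta)$ for the function belonging to $V=(e^{ic},0)$. Note that $\ell_{\pa_x}=\theta$ on $L$.

\begin{lemma}[basic identities]\label{lem:id}
On a normalized translator the following hold.
\begin{enumerate}
\item[$(a)$] $|\D\theta|=|H|\le1$, $|\D x|^2=1-|H|^2$, $\Delta x=-|H|^2$, and $|\langle\D x,\D\zeta\rangle|\le|H|$.
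\item[$(b)$] $d\zeta\wedge df=e^{i\theta}\langle\D x-i\D\theta,\D f\rangle\,dA$ for every function $f$.
\item[$(c)$] $\D\ell_V=JV^\perp$ and $\Delta\ell_V=\langle\D x,\D\ell_V\rangle$ for $V\in\R^3$.
\item[$(d)$] On a regular level curve $\{\theta=c\}$ with arclength $s$, we have $|d\ell_c/ds|=|H|$. In particular $\ell_c$ is strictly monotone on each component, and no component is compact.
\item[$(e)$] Where $H\ne0$, we can write $\varphi_1=G\varphi_2$ with $G=p+iq$, that is,
\[
\alpha_1=p\beta_1+q\beta_2,\qquad\alpha_2=q\beta_1-p\beta_2 .
\]
The metric is $(1+|G|^2)(\beta_1^2+\beta_2^2)$, and $|H|^{-2}=1+|G|^2$. Writing $df=f_1\beta_1+f_2\beta_2$, we have
\begin{equation}\label{eq:structure}
p_2-q_1=1+p^2,\qquad q_2+p_1=pq .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a) and (c) follow from $H=-\pa_x^\perp=J\D\theta$ and $\Delta X=H$, because $\pa_x$ is orthogonal to the $\zeta$-plane and to $JV$. In an oriented orthonormal frame $E_1,E_2$, the matrix of $(d\zeta,dz)$ is unitary with determinant $e^{i\theta}$. So $d\zeta(E_1)=e^{i\theta}d\bar z(E_2)$ and $d\zeta(E_2)=-e^{i\theta}d\bar z(E_1)$, which gives (b).

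Since $\varphi_2$ is complex linear on $TL$, the forms $\beta_1$ and $\beta_2=d\theta$ are orthogonal and both have length $|H|$. On $\{\theta=c\}$ we have $\beta_1=d\ell_c$. This gives (d) and the first assertions of (e). Finally, $d\alpha_1=-\beta_1\wedge\beta_2$, $d\beta_1=\alpha_1\wedge\beta_2=p\,\beta_1\wedge\beta_2$ and $d\alpha_2=d\beta_2=0$. Differentiating the expressions for $\alpha_1$ and $\alpha_2$ yields \eqref{eq:structure}.
\end{proof}

\subsection{Positivity of intersections}
For normalized translators $L$ and $L'$, let
\[
\Psi:L\times L'\to\C^2,\qquad\Psi(X,X')=X-X' .
\]
Define the \emph{intersection number} $I(L,L')$ as the supremum of $\deg(\Psi,U,0)$ over all relatively compact open sets $U\subset L\times L'$ such that $\Psi\neq0$ on $\pa U$. It is symmetric in $L$ and $L'$. The local degree at an isolated zero of $\Psi$ is the \emph{multiplicity} of that intersection. Thus the sum of the multiplicities of the isolated intersections is at most $I(L,L')$.

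\begin{proposition}[positivity of intersections, \cite{MW}, {\cite[Appendix E]{MS}}]\label{prop:pos}
Two embedded pseudoholomorphic discs through a point of an almost complex four-manifold either coincide near that point or have an isolated intersection there. In the second case the multiplicity is at least $1$, and it is at least $2$ if the discs are tangent.
\end{proposition}

\subsection{Structure of translators with finite entropy}
In this subsection $L$ is a normalized translator with bounded angle and finite entropy, and $L_t=L-t\pa_x$. Constants may depend on $L$. Finite entropy gives $\Area(L\cap B_R(X))\le CR^2$ for all balls.

Let $\Phi$ be the two-dimensional backward heat kernel centered at any point of spacetime. Since $\theta$ solves the heat equation along the flow, the weighted form of Huisken's monotonicity formula \cite{Hui}, \cite[Chapter 4]{Eck} gives
\begin{equation}\label{eq:mono}
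\frac d{dt}\int_{L_t}f(\theta)\Phi\le-\int_{L_t}f''(\theta)|H|^2\Phi
\end{equation}
for every nonnegative convex $f\in C^2(\R)$. We use the following result, whose application to translators goes back to \cite{NT}.

\begin{theorem}[blow-down, \cite{Neves,LLS}]\label{thm:blowdown}
Let $(L_t)$ be an ancient Lagrangian mean curvature flow with bounded area ratios and bounded single-valued angle. Every sequence $r\to\infty$ has a subsequence along which the flows $r^{-1}L_{r^2t}$, $t<0$, converge as Brakke flows to a static sum of nonzero integral special Lagrangian cones $C_1,\dots,C_k$ with angles $\theta_1<\dots<\theta_k$. Moreover, for $t<0$, $f\in C^2(\R)$ and $\phi\in C_c^\infty(\C^2)$,
\[
\int_{r^{-1}L_{r^2t}}f(\theta)\,\phi\longrightarrow\sum_jf(\theta_j)\int_{C_j}\phi .
\]
\end{theorem}

In our situation the rescaled mean curvature is $-r\pa_x^\perp$, and it is locally bounded in spacetime $L^2$ by \eqref{eq:mono} with $f=\theta^2$. Hence $\pa_x$ is tangent to the cones, and $C_j=m_jP_{\theta_j}$ for a positive integer $m_j$.

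By \eqref{eq:mono}, the integral $\int f(\theta)\Phi$ has a limit as $t\to-\infty$, and this limit equals $\sum m_jf(\theta_j)$ for every center. This has three consequences. First, the $\theta_j$ and $m_j$ do not depend on the sequence. We call them the \emph{asymptotic angles} of $L$ and their \emph{multiplicities}. Second, taking $f=1$,
\[
\ent[L]=m:=m_1+\dots+m_k .
\]
Third, taking $f$ to vanish exactly on $[\theta_1,\theta_k]$, we get $\inf\theta=\theta_1$ and $\sup\theta=\theta_k$.

Next we express these facts on the fixed surface $L$. Put
\[
Q(r)=\{|\zeta|\le r,\ |x|\le r^2\},\qquad Q_K^-(r)=\{|\zeta|\le Kr,\ -Kr^2\le x\le-r^2/K\}.
\]

\begin{lemma}[integral estimates]\label{lem:int}
For $r\ge1$ and fixed $K$,
\begin{equation}\label{eq:energy}
\Area(L\cap Q(r))\le Cr^3,\qquad\int_{L\cap Q(r)}|H|^2\le Cr,\qquad\int_{L\cap Q^-_K(r)}|H|^2=o(r).
\end{equation}
For every $F\in C_c(\C\times(-\infty,0)\times\R)$, as $r\to\infty$,
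\begin{equation}\label{eq:measure}
r^{-3}\int_LF\Big(\frac\zeta r,\frac x{r^2},\theta\Big)dA\longrightarrow\sum_jm_j\int_{-\infty}^0\int_\R F(se^{i\theta_j},t,\theta_j)\,ds\,dt .
\end{equation}
\end{lemma}

\begin{proof}
The set $L\cap Q(r)$ is covered by $Cr$ balls of radius $r$, which gives the area bound. A point of $L\cap Q(r)$, translated with the flow, lies in $B_{Cr}(0)$ at the times $|t-x|\le r$. So \eqref{eq:mono} with $f=\theta^2$ and center $(0,3r^2)$ gives $r\cdot r^{-2}\int_{L\cap Q(r)}|H|^2\le C$. With center $(0,0)$, the same argument bounds $r^{-1}\int_{L\cap Q_K^-(r)}|H|^2$ by a multiple of the integral of $|H|^2\Phi$ over the times $t\le-r^2/2K$. This is the tail of a convergent integral.

For \eqref{eq:measure}, apply Theorem~\ref{thm:blowdown} at time $t$ to $F(\zeta,t,\theta)\phi(x)$, where $\phi\in C_c(\R)$ and $\int\phi=1$, and integrate in $t$. The left side becomes
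\[
r^{-3}\int_L\int_\R F\Big(\frac\zeta r,\frac x{r^2}-\frac sr,\theta\Big)\phi(s)\,ds\,dA .
\]
The term $s/r$ is negligible by uniform continuity and the area bound.
\end{proof}

\begin{proposition}[pointwise asymptotics]\label{prop:asym}
Let $\Lambda=\bigcup_je^{i\theta_j}\R\subset\C$.
\begin{enumerate}
\item[$(a)$] For every $\eta>0$ there is $C_\eta$ such that $\dist(\zeta,\Lambda)\le\eta|\zeta|+C_\eta(1+|x|)^{1/2}$ on $L$. Consequently
\begin{equation}\label{eq:transv}
|\zeta|\le C\big(1+|\ell_c|+|x|^{1/2}\big)\quad\text{on }L,
\end{equation}
uniformly for $c$ in a compact set disjoint from $\bigcup_j(\theta_j+\pi\Z)$.
\item[$(b)$] For every $K$, $\dist(\theta,\{\theta_1,\dots,\theta_k\})\to0$ as $x\to-\infty$ within $L\cap\{|\zeta|^2\le K|x|\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Otherwise there are points $X_n\in L$ with $r_n:=|\zeta_n|\to\infty$, $x_n/r_n^2\to0$ and $\dist(\zeta_n,\Lambda)\ge\eta r_n$. The point $(\zeta_n,iy_n)$ lies on the flow at time $x_n$. Apply \eqref{eq:mono} with this center and $f=1$, starting from time $-\delta r_n^2$. In the limit Theorem~\ref{thm:blowdown} gives $1\le me^{-\eta^2/4\delta}$, which is false for small $\delta$. For \eqref{eq:transv}, use $|\zeta|\le C(\dist(\zeta,\Lambda)+|\ell_c|)$ and take $\eta$ small.

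(b) Let $X_n\in L$ satisfy $x_n=-r^2$ and $|\zeta_n|^2\le Kr^2$, where $r=r_n\to\infty$. Let $L^n$ be the component containing $X_n$ of
\[
L\cap\{|\zeta-\zeta_n|<r,\ |x+r^2|<r^2/2\}.
\]

We claim that the oscillation of $\theta$ on $L^n$ tends to zero. If not, along a subsequence $\theta(L^n)$ contains a fixed compact interval $E$ of positive length disjoint from $\bigcup_j(\theta_j+\pi\Z)$. For a regular value $c\in E$, follow the curve $\{\theta=c\}$ from a point of $L^n$. By Lemma~\ref{lem:id}(d), properness and \eqref{eq:transv}, the pair $(\ell_c,x)$ is unbounded along it. Stop when $\ell_c$ has changed by $r$ or $x$ has changed by $r^2/4$. By \eqref{eq:transv} the resulting arc lies in $Q_{K'}^-(r)$, with $K'$ independent of $n$ and $c$. By Lemma~\ref{lem:id}(d), $\int(4r^{-2}+r^{-1}|H|)\,ds\ge1$ on this arc. The coarea formula now gives
\[
|E|\le\int_{L\cap Q^-_{K'}(r)}\big(4r^{-2}|H|+r^{-1}|H|^2\big)\,dA .
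\]
The right side tends to zero by \eqref{eq:energy} and the Cauchy--Schwarz inequality. This proves the claim.

For $|t-x_n|\le r^2/4$, the surfaces $L^n-t\pa_x$ form a flow without boundary in the ball $B_{r/2}((\zeta_n,iy_n))$, and this flow passes through the center at time $x_n$. By the localized monotonicity formula \cite[Chapter 4]{Eck}, its area in the ball is at least $(x_n-t)/C$ for $0<x_n-t\le r^2/32$. Each point of $L^n$ stays in the ball for a time at most $r$. Integrating in $t$ gives $\Area(L^n)\ge r^3/C$. By the claim and \eqref{eq:measure}, every limit point of $\theta(X_n)$ must therefore be one of the $\theta_j$.
\end{proof}

\section{Proof of Theorem~\ref{thm:A}}

All translators in this section are normalized, with bounded angle and finite entropy.

\subsection{Finite entropy bounds the intersection number}
Let $L$ and $L'$ have asymptotic data $(\theta_i,m_i)$ and $(\theta'_j,m'_j)$, and entropies $m$ and $m'$. Set
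\[
N(L,L')=\sum_{0<\theta_i-\theta_j'\le\pi}m_im_j' .
\]

\begin{theorem}[B\'ezout inequality]\label{thm:bezout}
$I(L,L')\le\min\{N(L,L'),N(L',L)\}\le\frac12mm'$.
\end{theorem}

\begin{proof}
The two sums run over disjoint sets of pairs, which gives the second inequality. By symmetry it suffices to fix an admissible set $U$ and to show that $\deg(\Psi,U,0)\le N(L,L')$.

Replace $L'$ by $S_\vare L'$ for a small generic $\vare>0$. This changes neither the degree nor $N(L,L')$. Afterwards no difference $\theta_i-\theta_j'$ lies in $\pi\Z$, and by Sard's theorem $0$ and $\pi$ are regular values of
\[
\sigma=\theta-\theta':L\times L'\to\R .
\]
Primes denote quantities on the second factor. Write $\Psi=(\xi,\sigma)$ with $\xi=(\zeta-\zeta',x-x')\in\R^3$, and let
\[
\Sigma=\{0\le\sigma\le\pi\}\subset L\times L'.
\]
The unions of lines $\Lambda$ and $\Lambda'$ meet only at the origin, so Proposition~\ref{prop:asym}(a) gives
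\begin{equation}\label{eq:confine}
|\zeta|+|\zeta'|\le C\big(1+|\zeta-\zeta'|+|x|^{1/2}+|x'|^{1/2}\big)\quad\text{on }L\times L'.
\end{equation}

\emph{Step 1: a Stokes identity.}
Choose a smooth function $\rho_0$ on $\R^3$ with $\int\rho_0^2=1$, supported in a ball about the origin of radius less than $1/2$, so small that $\xi$ avoids this ball on $\pa U\cap\{\sigma=0\}$. Consider the closed form
\[
\Theta=\rho_0(\xi)^2\,d\xi_1\wedge d\xi_2\wedge d\xi_3 .
\]
Where $\sigma=0$, the tangent planes of $L$ and $L'$ are complex lines for the same structure $\cJ_y$. So the Jacobian of $\Psi$ is nonnegative there, and $\Theta\wedge d\sigma\ge0$. Where $\sigma=\pi$, the second plane has the opposite complex orientation by \eqref{eq:flip}, and $\Theta\wedge d\sigma\le0$. In both cases $\Theta$ is nonnegative on $\pa\Sigma$ with the boundary orientation. By the area formula its integral over $U\cap\{\sigma=0\}$ equals $\deg(\Psi,U,0)$.

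Fix $\psi\in C_c^\infty((1,2))$ with $\int\psi^2=1$, and put $\psi_r(x)=r^{-1}\psi(x/r^2)$. Let $\chi$ be the compactly supported function with $\chi'(x)=\psi_r(-x)^2-\psi_r(x)^2$. Then $\chi\ge0$, and $\chi=1$ on $[-r^2,r^2]$. By \eqref{eq:confine} and properness, $\chi(x)\Theta$ has compact support. For large $r$, Stokes' theorem gives
\begin{equation}\label{eq:stokes}
\deg(\Psi,U,0)\le\int_{\pa\Sigma}\chi\Theta=E_--E_+,\qquad E_\pm=\int_\Sigma\psi_r(\pm x)^2\,dx\wedge\Theta .
\end{equation}

Put $\mu=\langle\D x,\D\theta\rangle$ and $\delta^2=|H|^2+|H'|^2$, so that $|\mu|\le|H|$. By Lemma~\ref{lem:id}, $d\zeta\wedge dx=Z\,dA$ with $Z=e^{i\theta}(1-|H|^2-i\mu)$. Expanding the wedge product, we find
\begin{equation}\label{eq:jac}
\begin{gathered}
dx\wedge d\xi_1\wedge d\xi_2\wedge d\xi_3=\Im(Z\overline{Z'})\,dA\,dA',\\
\Im(Z\overline{Z'})=\sin\sigma-(\mu-\mu')\cos\sigma+O(\delta^2).
\end{gathered}
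\end{equation}

\emph{Step 2: $E_-\to N(L,L')$ as $r\to\infty$.}
Consider the map $\Pi=(x,\xi)$ from $\Sigma$ to $\R^4$, and the connected open set
\[
\mathcal O=\{r^2<-x<2r^2,\ |(\xi_1,\xi_2)|<r,\ |\xi_3|<r^2/2\}.
\]
By \eqref{eq:confine}, on $\Pi^{-1}(\mathcal O)$ both $X$ and $X'$ lie in $Q_K^-(r)$ for a fixed $K$. By Proposition~\ref{prop:asym}(b), $\sigma$ is then close to one of the numbers $\theta_i-\theta_j'$. So for large $r$ the set $\Pi^{-1}(\mathcal O)$ does not meet $\pa\Sigma$, and $\Pi$ is a proper map from this manifold to $\mathcal O$. Its degree is $E_-$.

The degree can be computed with any compactly supported form of integral one on $\mathcal O$. Using \eqref{eq:jac}, we get
\[
E_-=r^{-6}\int_\Sigma\psi\Big(\frac{-x}{r^2}\Big)^2\rho_0\Big(\frac{\zeta-\zeta'}r,\frac{x-x'}{r^2}\Big)^2\big(\sin\sigma+O(\delta)\big)\,dA\,dA'.
\]
The error term tends to zero by \eqref{eq:energy}. Apply \eqref{eq:measure} to both factors. The linear map $(s,s')\mapsto se^{i\theta_i}-s'e^{i\theta'_j}$ has Jacobian of absolute value $|\sin(\theta_i-\theta_j')|$. Hence each pair with $0<\theta_i-\theta_j'<\pi$ contributes exactly $m_im_j'$ to the limit.

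\emph{Step 3: $E_+\ge-C/r$.}
Let $W=\psi_r(x)\rho_0(\xi)$ and $S=\sin\sigma$, and let $Y$ be the gradient of $x+x'$ on $L\times L'$. Then $Y(S)=(\mu-\mu')\cos\sigma$, and $\operatorname{div}Y=-\delta^2$ by Lemma~\ref{lem:id}(a). Since $S$ vanishes on $\pa\Sigma$, an integration by parts in \eqref{eq:jac} gives
\begin{align*}
E_+&=\int_\Sigma W^2\big(S-Y(S)+O(\delta^2)\big)\\
&=\int_\Sigma\Big(S\big(W^2+2W\,Y(W)\big)+O(\delta^2W^2)\Big)
\ge-\int_\Sigma\big(Y(W)^2+C\delta^2W^2\big).
\end{align*}
In the last inequality we used $0\le S\le1$ on $\Sigma$.

By Lemma~\ref{lem:id}(a), $|Y(\xi)|\le C\delta$. Therefore $|W|\le Cr^{-1}$ and $|Y(W)|\le C(r^{-3}+r^{-1}\delta)$. On the support of $W$ in $\Sigma$ we have $|X-X'|\le4$, and both points lie in $Q(Cr)$ by \eqref{eq:confine}. Each surface has bounded area in balls of radius $4$, so \eqref{eq:energy} gives
\[
E_+\ge-C\int_{\Sigma\cap\operatorname{spt}W}\big(r^{-6}+r^{-2}\delta^2\big)\ge-C\big(r^{-3}+r^{-1}\big).
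\]
Letting $r\to\infty$ in \eqref{eq:stokes} finishes the proof.
\end{proof}

\subsection{Finite entropy implies finite total curvature}
Set
\[
D=N(L,L)\le\sum_{i<j}m_im_j\le\tfrac12m(m-1).
\]
Let $V\in\R^3$ and suppose that $\ell_V$ is not constant on $L$. By Lemma~\ref{lem:id}(c) and analyticity, the leading term of $\ell_V-\ell_V(X_0)$ at a critical point $X_0$ is a harmonic polynomial of some degree $n+1\ge2$. So the critical point is isolated, and $\D\ell_V$ has index $-n$ there. We call $n$ its multiplicity.

\begin{proposition}[bounded number of parallel tangent lines]\label{prop:crit}
If $\ell_V$ is not constant on $L$, then it has at most $D$ critical points, counted with multiplicity. In particular $V$ is tangent to $L$ at no more than $D$ points.
\end{proposition}

\begin{proof}
Orient the normal bundle so that $TL\oplus NL$ is positive. Then $J:NL\to TL$ reverses orientation. Since $\D\ell_V=JV^\perp$, the section $V^\perp$ has index $n$ at a critical point of multiplicity $n$.

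Take disjoint discs in $L$ around finitely many critical points, with no other critical points in their closures. We intersect $L$ with $L+\vare V$ near the diagonal over these discs. In the coordinates $(X,\exp_Xw)$ on $L\times L$,
\[
\Psi=-(w+\vare V^\top)-\vare V^\perp+O(|w|^2).
\]
For small $\vare>0$, the degree of $\Psi$ on a fixed thin neighborhood of the diagonal over the discs is therefore the sum of the indices of $V^\perp$. The translate $L+\vare V$ has the same asymptotic data as $L$, so Theorem~\ref{thm:bezout} bounds this sum by $D$.
\end{proof}

Where $H\neq0$, put $A_0=|H|^{-2}H\otimes d\theta\otimes d\theta$. This is the second fundamental form of the grim reaper plane tangent to $L$, and $|A_0|=|H|$.

\begin{theorem}[bounded total curvature]\label{thm:curv}
If $L$ is not a plane, then $H$ has at most $D$ zeros, and
\begin{equation}\label{eq:total}
\int_L\frac{|A-A_0|^2}{|H|}\,dA\le8\pi D\le4\pi m(m-1).
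\end{equation}
\end{theorem}

\begin{proof}
The first assertion is Proposition~\ref{prop:crit} for $V=\pa_x$. Where $H\ne0$, let $\tau=TL\cap\R^3\in\R P^2$ be the tangent line of the level curve of $\theta$. At most one direction $V$ has $\ell_V$ constant. By Proposition~\ref{prop:crit}, every other point of $\R P^2$ has at most $D$ preimages under $\tau$. The area formula gives
\begin{equation}\label{eq:areaformula}
\int_L|\operatorname{Jac}\tau|\,dA\le2\pi D .
\end{equation}

It remains to compute the Jacobian. Let $e=(e^{i\theta},0)$. By Lemma~\ref{lem:id}(e), the line $\tau$ is spanned by $n=pe+q\pa_x+Je$, which satisfies $\beta_1(n)=1$ and $\beta_2(n)=0$. By \eqref{eq:structure}, its derivatives are
\[
n_1=p_1e+q_1\pa_x,\qquad n_2=q_1e-p_1\pa_x+pn .
\]
Hence $|\det(n,n_1,n_2)|=|G_1|^2$, and
\[
|\operatorname{Jac}\tau|\,dA=|G_1|^2(1+|G|^2)^{-3/2}\,|\beta_1\wedge\beta_2| .
\]
The normal part of an ambient vector has length $|\varphi_1-G\varphi_2|(1+|G|^2)^{-1/2}$. Applying this to $n_1$, which is the derivative of $n$ in the direction $n$, gives $|A(\hat n,\hat n)|=|G_1|(1+|G|^2)^{-3/2}$ for $\hat n=n/|n|$. Lemma~\ref{lem:id}(e) now shows that
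\[
|\operatorname{Jac}\tau|=|A(\hat n,\hat n)|^2/|H| .
\]
Finally, $\langle(A-A_0)(\cdot,\cdot),J\cdot\rangle$ is a trace-free symmetric cubic form on a plane, and $A_0(\hat n,\hat n)=0$. So $|A-A_0|^2=4|A(\hat n,\hat n)|^2$, and \eqref{eq:total} follows from \eqref{eq:areaformula}.
\end{proof}

For $m=2$ the constant in \eqref{eq:total} cannot be improved; see \eqref{eq:sharp}.

\subsection{Finite entropy implies finite topology}
Let $c\notin\bigcup_j(\theta_j+\pi\Z)$, and define
\[
v=e^{-x}\sin(\theta-c),\qquad F=(\ell_c,v):L\to\R^2,\qquad\Gamma=\{v=0\}=\{\theta\in c+\pi\Z\}.
\]
The function $\ell_c$ is not constant, by \eqref{eq:measure}.

\begin{lemma}[branched covering]\label{lem:cover}
The set $L\setminus\Gamma$ has finite topology and Euler characteristic at least $m-D$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:id}(b) gives $d\ell_c\wedge df=-e^x\langle\D v,\D f\rangle\,dA$ for every $f$. So $\D\ell_c$ is $e^x\D v$ turned through a right angle. It follows that the Jacobian of $F$ has a fixed sign and vanishes only at the critical points of $\ell_c$. At a critical point of multiplicity $n$, the map $F$ is a branched covering of local degree $n+1$.

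The map $F$ is proper over $\{v\ne0\}$. Indeed, suppose that a divergent sequence in $L$ has $\ell_c$ and $\log|v|$ bounded. Then $x$ is bounded above, so by \eqref{eq:transv} we have $x\to-\infty$ and $|\zeta|^2\le C|x|$. By Proposition~\ref{prop:asym}(b), $|\sin(\theta-c)|$ is bounded below along the sequence. Thus $|v|\to\infty$, a contradiction.

Let $d_\pm$ be the number of sheets of $F$ over $\{\pm v>0\}$. Take $\rho_1\in C_c((-1,1))$ and $\rho_2\in C_c((1,2))$, each with integral one. For every $r$,
\[
d_++d_-=r^{-3}\int_L\rho_1\Big(\frac{\ell_c}r\Big)\rho_2\Big(\frac{\log|v|}{r^2}\Big)\frac{|d\ell_c\wedge dv|}{|v|}.
\]
On the support of the integrand, $x\le-r^2$, and $|\zeta|^2\le C|x|$ by \eqref{eq:transv}. So for large $r$ the function $|\sin(\theta-c)|$ is bounded below there. Consequently
\[
\log|v|=-x+O(1),\qquad\frac{|d\ell_c\wedge dv|}{|v|}=\big(|\sin(\theta-c)|+O(|H|)\big)\,dA .
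\]
By Lemma~\ref{lem:int} the integral converges to $\sum m_j=m$. The total branching order is at most $D$ by Proposition~\ref{prop:crit}, and the Riemann--Hurwitz formula gives the result.
\end{proof}

\begin{lemma}[level curves]\label{lem:level}
For almost every $c$, the set $\Gamma$ is a disjoint union of at most $m-1$ properly embedded lines in $L$.
\end{lemma}

\begin{proof}
We may assume that $L$ is not a plane. For almost every $c$, all numbers in $c+\pi\Z$ are regular values of $\theta$. By the coarea formula and \eqref{eq:energy},
\[
\int_0^\pi\int_{\Gamma\cap Q(n2^n)}|H|^{-1}\,ds\,dc\le Cn^38^n .
\]
Multiplying by $9^{-n}$ and summing, we see that for almost every $c$ the inner integral is $O(9^n)$. Fix such a $c$.

By Lemma~\ref{lem:id}(d), each component of $\Gamma$ is a line on which $\ell_c$ is strictly monotone. Suppose that $\ell_c$ is bounded on one of its ends. By \eqref{eq:transv} and properness, $|x|\to\infty$ on that end. For large $n$, the end contains an arc in $Q(n2^n)$ along which $|x|$ runs from $4^n$ to $4^{n+1}$. On this arc,
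\[
16^n\le\int|H|\,ds\int|H|^{-1}\,ds\le C\,9^n\int|d\ell_c| .
\]
This contradicts the boundedness of $\ell_c$.

Hence, for $c'\in c+\pi\Z$, each component of $\{\theta=c'\}$ meets the normalized plane $P_{c'}+(0,ic')$ in exactly one point. By Proposition~\ref{prop:pos} and Theorem~\ref{thm:bezout}, the number of these components is at most $\sum_{c'<\theta_i\le c'+\pi}m_i$. Only levels $c'>\theta_1$ occur, so the sum over $c'$ is at most $m-m_1\le m-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
All quantities in the statement are invariant under dilations, so we may assume that $L$ is normalized. We may also assume that it is not a plane. Since $\big||A|-|H|\big|\le|A-A_0|$ and $|H|\le1$, the curvature bound follows from Theorem~\ref{thm:curv}.

Choose $c$ as in Lemma~\ref{lem:level}, and let $n_\Gamma\le m-1$ be the number of components of $\Gamma$. By Lemma~\ref{lem:cover} and the Mayer--Vietoris sequence, $L$ has finite topology and Euler characteristic at least $m-D-n_\Gamma$. Since $L$ is connected and noncompact,
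\[
b_1(L)\le1-m+D+n_\Gamma\le D .
\]
If $L$ is almost calibrated, take instead $c\in(\theta_k-\pi,\theta_1)$. Then $\Gamma$ is empty, and $b_1(L)\le D-m+1\le\frac12(m-1)(m-2)$.
\end{proof}

\section{Application: uniqueness of the Joyce--Lee--Tsui translators}

We use the following facts, which are verified in the appendix. Let $0<\theta_2-\theta_1\le\pi$. If $\theta_2-\theta_1<\pi$, the \emph{model} with angles $\theta_1,\theta_2$ is the Joyce--Lee--Tsui translator with $\theta$ ranging over $(\theta_1,\theta_2)$. If $\theta_2-\theta_1=\pi$, the \emph{models} are the grim reaper planes with this range of $\theta$. Each model has entropy $2$ and asymptotic angles $\theta_1,\theta_2$. There is an increasing real analytic diffeomorphism $g:(\theta_1,\theta_2)\to\R$ such that $p=g(\theta)$ on every model. Moreover, each pair $(\theta,q)\in(\theta_1,\theta_2)\times\R$ occurs at some point of some model.

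\begin{proof}[Proof of Theorem~\ref{thm:B}]
Normalize $L$. Its entropy is $1$ or $2$. If there is only one asymptotic angle, then $\theta$ is constant and $L$ is a plane. So assume that there are two, $\theta_1<\theta_2$, each of multiplicity one. By the strong maximum principle, $\theta(L)=(\theta_1,\theta_2)$.

\emph{Step 1: $H\ne0$ everywhere, and $\theta_2-\theta_1\le\pi$.}
Let $X\in L$, let $c=\theta(X)$, and let $P$ be the translate of $P_c$ through $X$. Since $\theta$ is analytic and not constant, $X$ is an isolated intersection of $L$ and $P$. By Proposition~\ref{prop:pos} and Theorem~\ref{thm:bezout}, its multiplicity lies between $1$ and $N(L,P)\le1$. Thus $L$ is not tangent to $P$ at $X$, which means that $H(X)\ne0$. Also $N(L,P)=1$, which means that $\theta_2-c\le\pi$. Now let $c\to\theta_1$.

\emph{Step 2: $p=g(\theta)$ on $L$.}
By Step 1, $G=p+iq$ is defined on all of $L$. Consider the analytic function
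\[
\eta=\theta-g^{-1}(p).
\]
Suppose that $\vare:=\eta(X)\neq0$ at some point $X$. Note that $|\vare|<\theta_2-\theta_1$. Choose a point of a model at which the angle is $\theta(X)-\vare$ and $G$ takes the value $G(X)$. Applying $S_\vare$ and a translation in $\R^3$, we obtain a normalized translator $L'$ which is tangent to $L$ at $X$ and has asymptotic angles $\theta_1+\vare$ and $\theta_2+\vare$.

If $\vare>0$, then $N(L,L')=1$. If $\vare<0$, then $N(L',L)=1$. In either case $I(L,L')\le1$ by Theorem~\ref{thm:bezout}. By Proposition~\ref{prop:pos}, $L$ and $L'$ must coincide near $X$. Then $\eta\equiv\vare$ near $X$, and hence on $L$. This gives $\theta(L)\subset(\theta_1+\vare,\theta_2+\vare)$, which is absurd. So $\eta\equiv0$.

\emph{Step 3: integration.}
Now $p_1=0$ and $p_2=g'(\theta)$, so \eqref{eq:structure} becomes
\begin{equation}\label{eq:dq}
dq=(g'-1-g^2)\,\beta_1+gq\,\beta_2 .
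\end{equation}

Suppose first that $\theta_2-\theta_1<\pi$. In the notation of the appendix, define functions $s$ and $u$ on $L$ by $\vartheta(s)=\theta$ and $u=\kappa(s)q$. Then $\beta_2=\kappa\,ds$. By \eqref{eq:ode}, \eqref{eq:g} and \eqref{eq:dq},
\[
du=\kappa\big(\kappa^{-2}\beta_1+gq\beta_2\big)-bq\,\beta_2=\kappa^{-1}\beta_1 .
\]
Since $p=b/\kappa$ and $q=u/\kappa$, the four forms $\alpha_i,\beta_i$ on $L$ are given by \eqref{eq:coframe}. So the immersion of $L$ has the same differential as the composition of $(u,s):L\to\R^2$ with the map \eqref{eq:JLT}, and the two differ by a constant vector.

Suppose next that $\theta_2-\theta_1=\pi$. After a screw motion, $\theta_1=0$ and $g=-\cot\theta$. Then \eqref{eq:dq} says that $q\sin\theta$ is a constant $\lambda$. So $L$ and the surface \eqref{eq:reaper} have the same tangent planes at points with the same angle. On these planes the differentials of $u=-\Re\zeta$ and $\theta$ are linear coordinates. Hence the immersion of $L$ differs by a constant vector from the composition of $(u,\theta):L\to\R\times(0,\pi)$ with the map \eqref{eq:reaper}.

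In both cases the map from $L$ to the parameter domain of the model is a local diffeomorphism, and it is proper because $L$ is properly immersed. It is therefore a covering of a simply connected surface, hence a diffeomorphism.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
By the theorem of \cite{LSS} quoted in the introduction, the flow is special Lagrangian, a union of planes, or a translator. In the last case Theorem~\ref{thm:B} applies, and grim reaper planes are excluded because they are not almost calibrated. In the first two cases a hyperk\"ahler rotation makes $L$ a complex curve with quadratic area growth. Such a curve is algebraic, with degree equal to its entropy \cite{Stoll,LLS}. It is therefore a line or a smooth conic. A smooth conic with one point at infinity is a parabola, and an exact one with two points at infinity is a Lawlor neck \cite{LLS}.
\end{proof}

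\appendix
\section{The model translators}

Let $\gamma:\R\to\C$ be a self-expanding curve parametrized by arclength, with tangent angle $\vartheta$ and curvature $\kappa=\vartheta'>0$. The expander equation $\gamma''=\gamma^\perp$ says that $\gamma=e^{i\vartheta}(b+i\kappa)$, where $b=\langle\gamma,\gamma'\rangle$. Differentiating gives
\begin{equation}\label{eq:ode}
b'=1+\kappa^2,\qquad\kappa'=-b\kappa .
\end{equation}
For every interval $(\theta_1,\theta_2)$ of length less than $\pi$ there is such a curve with $\vartheta(\R)=(\theta_1,\theta_2)$; see \cite{JLT}. By \eqref{eq:ode}, $b$ is an increasing diffeomorphism of $\R$, and $\kappa$ has Gaussian decay. The ends of $\gamma$ are asymptotic to the lines $e^{i\theta_1}\R$ and $e^{i\theta_2}\R$.

\begin{proposition}[Joyce--Lee--Tsui translators]
The surface \eqref{eq:JLT} is a normalized translator with entropy $2$ and asymptotic angles $\theta_1,\theta_2$. It has $G=(b+iu)/\kappa$. The function $g$ defined by $g(\vartheta(s))=b/\kappa$ is an increasing analytic diffeomorphism of $(\theta_1,\theta_2)$ onto $\R$, and
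\begin{equation}\label{eq:g}
g'=1+g^2+\kappa^{-2}.
\end{equation}
\end{proposition}

\begin{proof}
Pulling back by \eqref{eq:JLT} gives
\begin{equation}\label{eq:coframe}
\alpha_1=b\,du+u\,ds,\qquad\alpha_2=u\,du-b\,ds,\qquad\beta_1=\kappa\,du,\qquad\beta_2=\kappa\,ds .
\end{equation}
Thus $\varphi_1=\kappa^{-1}(b+iu)\varphi_2$, and the surface is $\cJ$-holomorphic. The statements about $g$ follow from \eqref{eq:ode}.

The area element is $(u^2+|\gamma|^2)\,du\,ds$, and the distance from the origin is comparable to $u^2+s^2$ at infinity. So the immersion is proper and has quadratic area growth. For large $R$, the part in $\{x<-R\}$ consists of two sheets, one for each end of $\gamma$. They are graphs over $P_{\theta_1}$ and $P_{\theta_2}$ whose gradients tend to zero as $R\to\infty$. Hence the Gaussian areas of the flow tend to $2$ as $t\to-\infty$, with each of the two angles contributing $1$. By the monotonicity formula the entropy is $2$.
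\end{proof}

On this surface $|H|^2dA=\kappa^2\,du\,ds$, so $\int|H|^2=\infty$. On the other hand $G_1=i\kappa^{-2}$, and the computation in the proof of Theorem~\ref{thm:curv} gives
\begin{equation}\label{eq:sharp}
\int\frac{|A-A_0|^2}{|H|}\,dA=4\iint\frac{\kappa\,du\,ds}{(u^2+|\gamma|^2)^{3/2}}=8\int\frac{\kappa\,ds}{|\gamma|^2}=8\big(\pi-(\theta_2-\theta_1)\big).
\end{equation}
Here $\int\kappa|\gamma|^{-2}ds$ is the polar angle swept out by $\gamma$. As $\theta_2-\theta_1\to0$, the value \eqref{eq:sharp} tends to the bound $8\pi$ of \eqref{eq:total}.

Finally, for $\lambda\in\R$ consider
\begin{equation}\label{eq:reaper}
(u,\theta)\longmapsto\big(-u+i\lambda\theta,\ \lambda u+(1+\lambda^2)\log\sin\theta+i\theta\big),\qquad(u,\theta)\in\R\times(0,\pi).
\end{equation}
This is the product of the line $\R(-1,\lambda)$ with a grim reaper in the orthogonal complex line. Its entropy is $2$, and its asymptotic angles are $0$ and $\pi$. Substitution gives $\varphi_1=G\varphi_2$ with
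\[
G=\frac{-\cos\theta+i\lambda}{\sin\theta}.
\]
These surfaces and their images under screw motions are the models of width $\pi$, with $g(\theta)=-\cot(\theta-\theta_1)$.

\begin{thebibliography}{99}

\bibitem{Ang} S. Angenent, \emph{The zero set of a solution of a parabolic equation}, J. Reine Angew. Math. 390 (1988).

\bibitem{CSSZ} K. Choi, D.-H. Seo, W.-B. Su and K.-W. Zhao, \emph{Classification of ancient finite-entropy curve shortening flows}, arXiv:2603.09112.

\bibitem{CM} T. H. Colding and W. P. Minicozzi II, \emph{Generic mean curvature flow I; generic singularities}, Ann. of Math. 175 (2012).

\bibitem{Eck} K. Ecker, \emph{Regularity theory for mean curvature flow}, Birkh\"auser, 2004.

\bibitem{GM} J. A. G\'alvez and P. Mira, \emph{Uniqueness of immersed spheres in three-manifolds}, J. Differential Geom. 116 (2020).

\bibitem{Hui} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990).

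\bibitem{IJS} Y. Imagi, D. Joyce and J. Oliveira dos Santos, \emph{Uniqueness results for special Lagrangians and Lagrangian mean curvature flow expanders in $\C^m$}, Duke Math. J. 165 (2016).

\bibitem{Joyce} D. Joyce, \emph{Conjectures on Bridgeland stability for Fukaya categories of Calabi--Yau manifolds, special Lagrangians, and Lagrangian mean curvature flow}, EMS Surv. Math. Sci. 2 (2015).

\bibitem{JLT} D. Joyce, Y.-I. Lee and M.-P. Tsui, \emph{Self-similar solutions and translating solitons for Lagrangian mean curvature flow}, J. Differential Geom. 84 (2010).

\bibitem{LLS} B. Lambert, J. D. Lotay and F. Schulze, \emph{Ancient solutions in Lagrangian mean curvature flow}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 22 (2021).

\bibitem{LN} J. D. Lotay and A. Neves, \emph{Uniqueness of Lagrangian self-expanders}, Geom. Topol. 17 (2013).

\bibitem{LSS} J. D. Lotay, F. Schulze and G. Sz\'ekelyhidi, \emph{Ancient solutions and translators of Lagrangian mean curvature flow}, Publ. Math. Inst. Hautes \'Etudes Sci. 140 (2024).

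\bibitem{MS} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, second edition, Amer. Math. Soc., 2012.

\bibitem{MW} M. Micallef and B. White, \emph{The structure of branch points in minimal surfaces and in pseudoholomorphic curves}, Ann. of Math. 141 (1995).

\bibitem{Neves} A. Neves, \emph{Singularities of Lagrangian mean curvature flow: zero-Maslov class case}, Invent. Math. 168 (2007).

\bibitem{NT} A. Neves and G. Tian, \emph{Translating solutions to Lagrangian mean curvature flow}, Trans. Amer. Math. Soc. 365 (2013).

\bibitem{Stoll} W. Stoll, \emph{The growth of the area of a transcendental analytic set, I, II}, Math. Ann. 156 (1964).

\bibitem{Su} W.-B. Su, \emph{$f$-minimal Lagrangian submanifolds in K\"ahler manifolds with real holomorphy potentials}, Int. Math. Res. Not. (2021).

\bibitem{SZ} W.-B. Su and K.-W. Zhao, \emph{On bounds of entropy and total curvature for ancient curve shortening flows}, arXiv preprint, October 2024.

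\end{thebibliography}

\end{document}
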